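\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{The Johnson homomorphism beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hain and Morita asked whether the Johnson homomorphism is injective on the Torelli Lie algebra outside weight $2$. For a surface of genus $g\geq 8$ with one boundary component, we prove that this is so in all weights up to $4g-5$. The stable theory reaches weight $g/3$. In the same range we describe the Johnson image and the homology of the Torelli Lie algebra in terms of their stable counterparts. The proof bounds the syzygies that symplectic invariant theory creates in finite genus. The question remains open in higher weights.
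\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

\noindent The Torelli group of a surface has two standard filtrations. The lower central series is intrinsic to the group, while the Johnson filtration records its action on the fundamental group of the surface. The Johnson homomorphism compares the associated graded Lie algebras.

\subsection{Fixed genus} --- Let $\Sigma_g$ be a compact oriented surface of genus $g$ with one boundary component. Put $H_g=H_1(\Sigma_g,\bC)$, and let $I_g$ be the Torelli group of $\Sigma_g$. The \emph{Torelli Lie algebra} is
\[
\ft_g=\bigoplus_{k\geq1}\ft_g(k),\qquad \ft_g(k)=(\gamma_kI_g/\gamma_{k+1}I_g)\otimes\bC ,
\]
where $\gamma_\bullet$ is the lower central series. We call $k$ the \emph{weight}. The Johnson homomorphism $\tau_g$ maps $\ft_g$ to the derivations of the free Lie algebra on $H_g$. In weight $k$ we view it as a map $\ft_g(k)\to H_g^{\otimes(k+2)}$, with image $\fm_g(k)$.

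The map $\tau_g$ is injective in weight $1$ \cite{Joh85}. In weight $2$ it has a one-dimensional kernel, related to the Casson invariant. The following problem goes back to Hain and Morita (see \cite{Hai97}, \cite{Mor99} and the survey \cite{Hai20}).

\medskip
\noindent\textit{Question.} --- \textit{Is $\tau_g$ injective in every weight $k\geq3$?}

\subsection{Large genus} --- Much more is known when the genus is large compared with the weight. Morita, Sakasai and Suzuki \cite{MSS20} answered the question in that setting for $k\leq6$. Kupers and Randal-Williams \cite{KR23} proved that in weights $k\leq g/3$ the Lie algebra $\ft_g$ is Koszul, and that the kernel of $\tau_g$ there is central and invariant under the symplectic group. Felder, Naef and Willwacher \cite{FNW23} obtained stable Koszulness independently, using graph complexes. Naef and Willwacher \cite{NW26} have since applied these complexes to the stable Johnson homomorphism.

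The bound $g/3$ has a simple origin. An element of weight $k$ is built from $3k$ vectors of $H_g$, and $H_g^{\otimes 3k}$ decomposes in the same way for all $g\geq3k$.

\subsection{Main results} --- We give a positive answer in a range about twelve times as long (Section~\ref{sec:proofs}).

\medskip
\noindent\textit{Theorem 1.} --- \textit{Let $g\geq8$ and $3\leq k\leq4g-5$. Then $\tau_g$ is injective on $\ft_g(k)$.}
\medskip

In most of these weights the decomposition of $H_g^{\otimes(k+2)}$ is no longer stable. The Johnson image is nevertheless determined by the stable one.

\medskip
\noindent\textit{Theorem 2.} --- \textit{Let $g\geq8$ and $3\leq k\leq4g-5$. For every $G\geq g$ we have}
\[
\fm_g(k)=\fm_G(k)\cap H_g^{\otimes(k+2)}.
\]
\textit{The character of $\fm_g(k)$ is obtained from the stable character by the symplectic modification rule.}
\medskip

The stable character is computed in \cite{GG17} and \cite{KR23}. We also identify the homology of $\ft_g$ in these weights (Corollary~\ref{cor:homology}), with the following consequence.

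\medskip
\noindent\textit{Theorem 3.} --- \textit{Let $g\geq8$ and $k\leq4g-5$. The weight $k$ part of $H_p(\ft_g)$ vanishes if $p\neq k$ and $p<\min\{(g-1)/3,\ 2g-k/2\}$.}

\subsection{Method and scope} --- We pass from infinite genus to genus $g$ by the specialization functor of Sam and Snowden \cite{SS15}. This functor is only left exact. Its derived functors, computed by Sam, Snowden and Weyman \cite{SSW13}, record the relations that hold in genus $g$ for reasons of invariant theory, together with their syzygies. The simplest relations come from the Lefschetz $\mathfrak{sl}_2$-action on $\bigwedge^\bullet H_g$.

We apply the derived functors to the Koszul dual of the stable Torelli Lie algebra. Unstable terms can occur from about weight $g/3$ on. However, only those of homological degree at most $2$ can affect generators and relations, and we show that none occurs before weight $4g-4$. This estimate (Theorem~\ref{thm:estimate}) and the resulting comparison (Theorem~\ref{thm:compare}) are the new points.

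We do not settle the question in full. Our argument says nothing about weights $k\geq4g-4$ or about $g\leq7$.

\subsection*{Conventions} --- Vector spaces are over $\bC$. The assertions about kernels, images and vanishing descend to $\mathbb{Q}$. For a partition $\lambda$, we write $|\lambda|$ for its size, $\lambda_j$ for the length of its $j$-th row, and $\lambda'_j$ for the length of its $j$-th column. The associated Schur functor is $\bS_\lambda$. We regard $\bigwedge^kV$ as a subspace of $V^{\otimes k}$.

\section{The Torelli Lie algebra in infinite genus}

\noindent This section collects the known facts about $\ft_g$ that we use. Passing to the limit in $g$, we obtain a Koszul Lie algebra and two exact complexes.

\subsection{Presentation}\label{sec:presentation} --- Assume $g\geq6$ and put $V_g=\bigwedge^3H_g$. Johnson \cite{Joh85} identified $\ft_g(1)$ with $V_g$, and Hain \cite{Hai97} proved that $\ft_g$ is quadratic:
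\[
\ft_g=\Lie(V_g)/(R_g),\qquad R_g\subset{\textstyle\bigwedge^2}V_g .
\]
By Habegger and Sorger \cite{HS00} (see also \cite{HM09}), the space $R_g$ is the kernel of a map
\[
\beta_g\colon{\textstyle\bigwedge^2}V_g\to H_g^{\otimes4}\oplus\bC .
\]
Its first component is the bracket of derivations. Its second sends the wedge of $x_1\wedge x_2\wedge x_3$ and $y_1\wedge y_2\wedge y_3$ to $\det(\omega(x_i,y_j))$, where $\omega$ is the intersection form. Both are given by contractions with $\omega$, through formulas independent of $g$.

\subsection{The limit} --- The inclusions $\Sigma_g\subset\Sigma_{g+1}$ induce maps $\ft_g\to\ft_{g+1}$ compatible with the Johnson homomorphisms. We denote direct limits by dropping the index $g$. This defines $H$, $V$, $R$, $\beta$, $\ft$, $\fm$ and $\tau$. Since $R=\ker\beta$, we have
\begin{equation}\label{eq:R}
R_g=R\cap{\textstyle\bigwedge^2}V_g .
\end{equation}
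The enveloping algebras of $\ft_g$ and $\ft$ are
\[
U_g=T(V_g)/(R_g),\qquad U=T(V)/(R).
\]
Their parts of weight $k$ are written $U_g(k)$ and $U(k)$.

\subsection{Theorem \textup{(Kupers and Randal-Williams \cite{KR23}, Theorems A and B)}}\label{thm:KR} --- \textit{Fix $k$, and let $g$ be sufficiently large.}

(i) \textit{The weight $k$ part of $H_p(\ft_g)$ is zero for $p\neq k$.}

(ii) \textit{The kernel of $\tau_g$ in weight $k$ is central in $\ft_g$, and $\Sp(H_g)$ acts trivially on it.}

\subsection{Koszul complexes} --- Put $A_1=V$, and for $k\geq2$ put
\[
A_k=\bigcap_{a+b=k-2}V^{\otimes a}\otimes R\otimes V^{\otimes b}\ \subset\ {\textstyle\bigwedge^k\bigwedge^3}H .
\]
These spaces form the quadratic dual coalgebra of $U$. Homology commutes with direct limits, so Theorem~\ref{thm:KR}~(i) shows that $U$ is Koszul. We use this in its two standard forms (\cite{LV12}, Section~3.4).

First, the cobar complex of $\bigoplus_kA_k$ resolves $U$. In weight $k$ it is the exact sequence
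\begin{equation}\label{eq:cobar}
0\to\Omega^{1-k}\to\cdots\to\Omega^{-1}\to\Omega^0\to U(k)\to0,
\qquad
\Omega^{p-k}=\bigoplus A_{k_1}\otimes\cdots\otimes A_{k_p}.
\end{equation}
Second, the bar complex of $U$ gives the exact sequence
\begin{equation}\label{eq:bar}
0\to A_k\to B_k\to B_{k-1}\to\cdots\to B_1\to0,
\qquad
B_p=\bigoplus U(k_1)\otimes\cdots\otimes U(k_p).
\end{equation}
Both sums run over the $p$-tuples of positive integers with $k_1+\cdots+k_p=k$. All maps are equivariant under $\Sp=\bigcup_g\Sp(H_g)$.

\section{Specialization to finite genus}

\noindent Here we review the specialization functor and its derived functors. We then extract the numerical information needed later.

\subsection{The stable category}\label{sec:category} --- Let $\Rep(\Sp)$ be the category of representations of $\Sp$ that are subquotients of finite sums of tensor powers of $H$. It contains every term of \eqref{eq:cobar} and \eqref{eq:bar}. The following facts are in \cite{SS15}, Section~4.

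(i) Every object has finite length. The simple objects are indexed by all partitions: $L_\lambda$ is the traceless part of $\bS_\lambda H$. If $L_\lambda$ is a composition factor of $\bS_\nu H$, then $\lambda\subset\nu$.

(ii) The injective objects are the finite sums of the $\bS_\lambda H$. Every object has a finite injective resolution.

(iii) For $g\geq0$, let $\Gamma_g(X)$ be the subspace of $X$ fixed by the symplectic group of the orthogonal complement of $H_g$ in $H$. Then $\Gamma_g$ is a left exact tensor functor to representations of $\Sp(H_g)$, and $\Gamma_g(H)=H_g$.

In particular, $\Gamma_g(X)=X\cap H_g^{\otimes n}$ for $X\subset H^{\otimes n}$. By \eqref{eq:R} we get $\Gamma_g(R)=R_g$ for $g\geq6$. We write $\Gamma_g^i$ for the $i$-th right derived functor of $\Gamma_g$, and call $X$ \emph{acyclic} if $\Gamma^i_g(X)=0$ for all $i>0$.

\subsection{Lemma}\label{lem:kunneth} --- \textit{For $X,Y$ in $\Rep(\Sp)$ we have}
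\[
\Gamma_g^q(X\otimes Y)\simeq\bigoplus_{a+b=q}\Gamma_g^a(X)\otimes\Gamma_g^b(Y).
\]

\begin{proof}
By (ii), a tensor product of injectives is injective. The tensor product of injective resolutions of $X$ and $Y$ is therefore an injective resolution of $X\otimes Y$. Now use (iii) and the K\"unneth formula.
\end{proof}

\subsection{The modification rule}\label{sec:rule} --- Given a partition $\lambda$, consider the strictly decreasing sequence
\[
a_j=\lambda'_j-g-j\qquad(j\geq1).
\]
Call $\lambda$ \emph{regular} if the numbers $|a_j|$ are non-zero and pairwise distinct. In that case arrange them as $b_1<b_2<\cdots$. Since $b_m=g+m$ for large $m$, there is a unique partition $\mu$ with at most $g$ rows such that
\[
b_m=g+m-\mu'_m\qquad(m\geq1).
\]
Let $I$ be the finite set of indices $m$ such that $b_m$, rather than $-b_m$, occurs among the $a_j$. Put
\[
i(\lambda)=\sum_{m\in I}m .
\]
This is the length of the signed permutation taking $(a_j)$ to $(-b_m)$, with respect to the adjacent transpositions and the sign change of the first entry.

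\subsection{Theorem \textup{(Sam, Snowden and Weyman \cite{SSW13}, Section~3; \cite{SS15}, Section~4.4)}}\label{thm:SSW} --- \textit{We have $\Gamma_g^i(L_\lambda)=0$ unless $\lambda$ is regular and $i=i(\lambda)$. In that case $\Gamma_g^i(L_\lambda)$ is the irreducible representation of $\Sp(H_g)$ with highest weight $\mu$.}

\medskip
On characters, the operation $\sum_i(-1)^i\Gamma_g^i$ is the classical modification rule \cite{KT87}.

\subsection{Example} --- For $\lambda=(1^n)$ with $n\geq2$, contraction with $\omega$ gives the injective resolution $\bigwedge^nH\to\bigwedge^{n-2}H$. Thus $\Gamma^1_g(L_\lambda)$ is the cokernel of the lowering operator of the Lefschetz $\mathfrak{sl}_2$-action on $\bigwedge^\bullet H_g$. It is non-zero exactly for $g+2\leq n\leq2g+2$. These are the values of $n$ for which $\lambda$ is regular with $I=\{1\}$.

\subsection{Lemma}\label{lem:numerics} --- \textit{Let $\lambda$ be regular, with $\mu$ and $I$ as above.}

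(i) \textit{We have}
\[
|\lambda|=2i(\lambda)+|\mu|+2\sum_{m\in I}(g-\mu'_m).
\]

(ii) \textit{If $I$ has largest element $m\geq2$, then $\lambda'_1=2g+m+1-\mu'_m$ and $\lambda_1\geq m$.}

\begin{proof}
For large $N$, the numbers $a_1,\ldots,a_N$ are obtained from $-b_1,\ldots,-b_N$ by changing the signs indexed by $I$ and reordering. Comparing the two sums gives
\[
|\lambda|-|\mu|=2\sum_{m\in I}b_m ,
\]
which is (i).

For (ii), the largest term of $(a_j)$ is $a_1=b_m$. This gives the value of $\lambda'_1$. The $m$ largest terms are $b_m$ and $\pm b_1,\ldots,\pm b_{m-1}$ for suitable signs, so $a_m\geq-b_{m-1}$. Hence
\[
\lambda'_m=a_m+g+m\geq1+\mu'_{m-1}\geq1,
\]
and $\lambda$ has at least $m$ columns.
\end{proof}

\section{Unstable syzygies of the Koszul dual}

\noindent The space $A_k$ sits in homological degree $k$, so $\Gamma_g^i(A_k)$ contributes in degree $k-i$. We bound this degree from below when $i>0$.

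\subsection{Theorem}\label{thm:estimate} --- \textit{Let $g\geq6$ and $i>0$. If $\Gamma_g^i(A_k)\neq0$, then}
\[
k-i\ \geq\ \min\Big\{\frac{g-1}{3},\ 2g-\frac k2\Big\}.
\]
\textit{In particular, $k-i\geq3$ if $g\geq8$ and $k\leq4g-5$.}

\medskip
Counting boxes alone does not give this bound. For instance, the hook $\lambda=(m,1^{2g+m})$ has $i(\lambda)=m$ and only $2g+2m$ boxes. The next lemma controls such shapes.

\subsection{Lemma}\label{lem:hook} --- \textit{If $L_\lambda$ is a composition factor of $\bigwedge^k\bigwedge^3H$, then}
\[
|\lambda|\leq3k\qquad\text{\textit{and}}\qquad\lambda'_1+2\lambda_1\leq3k+3 .
\]

\begin{proof}
By Section~\ref{sec:category}~(i), we have $\lambda\subset\nu$ for some $\nu$ such that $\bS_\nu$ is a summand of the functor $\bigwedge^k\bigwedge^3$. Since $|\nu|=3k$, the first inequality holds. It suffices to prove the second one for $\nu$.

The decomposition of $\bigwedge^k\bigwedge^3$ into Schur functors is also valid on super vector spaces. Take $E=\bC x\oplus E_0$, where $x$ is odd and $E_0$ has an even basis $e_1,\ldots,e_{3k}$. In an exterior power, odd vectors may be repeated and even vectors may not.

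Put $\ell=\nu'_1$. Then $\bS_\nu E$ has the summand
\[
{\textstyle\bigwedge^\ell}(\bC x)\otimes\bS_{\nu/(1^\ell)}E_0 .
\]
The first factor is the line spanned by $x^\ell$. The shape $\nu/(1^\ell)$ is the partition $(\nu_1-1,\ldots,\nu_\ell-1)$. So $\bS_\nu E$ contains a non-zero weight vector of degree $\ell$ in $x$ and degree $\nu_1-1$ in $e_1$. It follows that $\bigwedge^k\bigwedge^3E$ contains a non-zero monomial with these degrees.

This monomial is a wedge of $k$ monomials of $\bigwedge^3E$. Each of them contains $e_1$ at most once, so exactly $\nu_1-1$ of them contain $e_1$. The monomial $x\wedge x\wedge e_1$ is even and occurs at most once in the wedge. Every other monomial containing $e_1$ also contains some $e_j$ with $j\geq2$. The total degree in these $e_j$ is therefore at least $\nu_1-2$, and
\[
3k\geq\ell+(\nu_1-1)+(\nu_1-2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\textup{\ref{thm:estimate}}} --- By the long exact sequence of derived functors, some composition factor $L_\lambda$ of $A_k$ has $\Gamma_g^i(L_\lambda)\neq0$. By Theorem~\ref{thm:SSW}, the partition $\lambda$ is regular and $i=i(\lambda)$. Let $\mu$ and $I$ be as in Section~\ref{sec:rule}. The set $I$ is non-empty because $i>0$. Let $m$ be its largest element, and put
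\[
d=|\mu|+2\sum_{n\in I}(g-\mu'_n).
\]
Each term $g-\mu'_n$ is non-negative. Lemmas~\ref{lem:numerics}~(i) and~\ref{lem:hook} give
\begin{equation}\label{eq:size}
3k\geq2i+d,\qquad\text{that is,}\qquad3(k-i)\geq d-i .
\end{equation}
Since $|\mu|\geq m\mu'_m$, we also have
\begin{equation}\label{eq:d}
d\geq2g+(m-2)\mu'_m .
\end{equation}
We distinguish four cases.

\textit{Case 1: $m=1$.} Here $i=1$, and \eqref{eq:d} gives $d\geq g$. Hence $3(k-i)\geq g-1$.

\textit{Case 2: $m=2$ or $m=3$.} Here $i\leq6$ and $d\geq2g$. Hence $3(k-i)\geq2g-6\geq g-1$.

\textit{Case 3: $m\geq4$ and $I\subset\{1,m\}$.} Here $i\leq m+1$. If $\mu'_m\geq1$, then $d\geq2g+m-2$, and \eqref{eq:size} gives $3(k-i)\geq2g-3$. If $\mu'_m=0$, then Lemmas~\ref{lem:numerics}~(ii) and~\ref{lem:hook} give
\[
3k\geq(2g+m+1)+2m-3=2g+3m-2,
\]
so that $3(k-i)\geq2g-5$. Both bounds are at least $g-1$.

\textit{Case 4: $m\geq4$ and $I$ contains some $n$ with $2\leq n<m$.} Here
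\[
|\mu|\geq(\mu'_1+\mu'_2)+(\mu'_3+\mu'_4)\geq2\mu'_n+2\mu'_m .
\]
Keeping only the terms indexed by $n$ and $m$ in the definition of $d$, we get $d\geq4g$. Then \eqref{eq:size} gives $3k\geq2i+4g$, which says that $k-i\geq2g-k/2$.

This proves the inequality. If $g\geq8$ and $k\leq4g-5$, both entries of the minimum are greater than $2$, so the integer $k-i$ is at least $3$. \qed

\section{Comparison with the stable Lie algebra}

\noindent We apply the estimate to the two Koszul complexes. The cobar complex identifies $\ft_g$ with the specialization of $\ft$, and the bar complex then computes its homology. In this section $g\geq8$.

\subsection{Theorem}\label{thm:compare} --- \textit{Let $1\leq k\leq4g-5$. Then $U(k)$ and $\ft(k)$ are acyclic, and the natural maps}
\[
U_g(k)\to\Gamma_g\big(U(k)\big),\qquad\ft_g(k)\to\Gamma_g\big(\ft(k)\big)
\]
\textit{are isomorphisms.}

\begin{proof}
The finite resolution \eqref{eq:cobar} gives a convergent spectral sequence
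\[
E_1^{-n,q}=\Gamma_g^q(\Omega^{-n})\ \Longrightarrow\ \Gamma_g^{q-n}\big(U(k)\big).
\]
By Lemma~\ref{lem:kunneth}, the term $E_1^{-n,q}$ is a sum of spaces
\[
\Gamma_g^{q_1}(A_{k_1})\otimes\cdots\otimes\Gamma_g^{q_p}(A_{k_p}),
\]
with $\sum_sq_s=q$, $\sum_sk_s=k$ and $p=k-n$. For such a space,
\[
n-q=\sum_{s=1}^p(k_s-q_s-1).
\]
Suppose the space is non-zero. A term of this sum with $q_s=0$ is non-negative. A term with $q_s>0$ is at least $2$ by Theorem~\ref{thm:estimate}, since $k_s\leq4g-5$. Thus every non-zero $E_1^{-n,q}$ with $q>0$ has total degree at most $-2$.

It follows that there are no terms of positive total degree, so $U(k)$ is acyclic. In total degrees $-1$ and $0$, the only terms are $E_1^{-1,0}$ and $E_1^{0,0}$. Therefore
\[
\Gamma_g(\Omega^{-1})\to\Gamma_g(\Omega^0)\to\Gamma_g\big(U(k)\big)\to0
\]
is exact. As $\Gamma_g(V)=V_g$ and $\Gamma_g(R)=R_g$, the first map is a signed sum of inclusions
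\[
\bigoplus_{a+b=k-2}V_g^{\otimes a}\otimes R_g\otimes V_g^{\otimes b}\to V_g^{\otimes k}.
\]
Its cokernel is $U_g(k)$. This proves the first isomorphism.

The Poincar\'e--Birkhoff--Witt symmetrization makes a Lie algebra a direct summand of its enveloping algebra. This decomposition is functorial and respects weights. So $\ft(k)$ is a summand of $U(k)$ in $\Rep(\Sp)$, and the second map of the theorem is a summand of the first. The remaining assertions follow.
\end{proof}

\subsection{Corollary}\label{cor:homology} --- \textit{For $1\leq p\leq k\leq4g-5$, the weight $k$ part of $H_p(\ft_g)$ is isomorphic to $\Gamma_g^{k-p}(A_k)$.}

\begin{proof}
By Theorem~\ref{thm:compare} and Lemma~\ref{lem:kunneth}, every term $B_p$ of \eqref{eq:bar} is acyclic. The complex $\Gamma_g(B_\bullet)$ therefore computes the derived functors of $A_k$, with $B_p$ in cohomological degree $k-p$.

The map $U_g\to U$ is a homomorphism of algebras. So Theorem~\ref{thm:compare} also identifies $\Gamma_g(B_\bullet)$ with the weight $k$ part of the bar complex of $U_g$. That complex computes $H_\bullet(\ft_g)$.
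\end{proof}

Theorem~3 follows from this corollary and Theorem~\ref{thm:estimate}.

\section{The kernel and image of the Johnson homomorphism}

\noindent Theorem~\ref{thm:compare} reduces Theorems~1 and~2 to the injectivity of $\tau$ in infinite genus. That statement belongs to the stable theory (compare \cite{NW26}), and we claim no novelty for it. We include a short deduction from published results.

\subsection{Graph complexes}\label{sec:graphs} --- Let $\mathcal{G}_g$ be the graph complex $\mathsf{GC}_{(g),1}$ of \cite{FNW23}, in the case of surfaces. It is spanned by connected graphs without tadpoles, whose vertices carry decorations in $H_g$. Each vertex has valence at least $3$, counting decorations. A graph with $v$ vertices, $e$ edges and $h$ decorations has
\[
\text{degree } 2v-e-h+1\qquad\text{and}\qquad\text{weight } 2(e-v)+h .
\]
The differential splits a vertex, or joins two decorations into an edge by means of $\omega$. The Lie bracket joins decorations on two different graphs. Both operations commute with the inclusions $\mathcal{G}_g\subset\mathcal{G}_{g+1}$. We use two results.

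(i) (\cite{FNW23}.) In a fixed weight and for large $g$, the cohomology of $\mathcal{G}_g$ is concentrated in degree $0$. In that weight, the Lie algebra map sending $V_g$ to the one-vertex graphs identifies it with $\Lie(V_g)/(R_g')$. Here $R_g'$ is the kernel of the first component of $\beta_g$.

(ii) (Willwacher \cite{Wil15}, Theorem~1.1.) Let $\mathsf{GC}_2$ be Kontsevich's complex of such graphs without decorations, graded by $2v-e-2$. Its cohomology vanishes in negative degrees.

\subsection{Proposition}\label{prop:stable} --- \textit{For $k\geq3$, the map $\tau\colon\ft(k)\to H^{\otimes(k+2)}$ is injective.}

\begin{proof}
The kernel of $\tau$ is the direct limit of the kernels of the $\tau_g$. By Theorem~\ref{thm:KR}~(ii), it is fixed by $\Sp$. In weight $k$ it thus lies in $\Gamma_0(\ft(k))$, and we show that this space is zero.

The Lie algebra $\Lie(V_g)/(R_g')$ is the quotient of $\ft_g$ by the ideal generated by the kernel of $\tau_g$ in weight $2$. For large $g$ that kernel is central, so the two Lie algebras agree in weight $k$.

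Let $\mathcal{G}(k)$ be the weight $k$ part of $\bigcup_g\mathcal{G}_g$. There are finitely many shapes of graphs of weight $k$, and each contributes a summand of a tensor power of $H$. So $\mathcal{G}(k)$ is a bounded complex of injectives in $\Rep(\Sp)$. By Section~\ref{sec:graphs}~(i), its only cohomology is $\ft(k)$, in degree $0$. Hence
\[
\Gamma_0\big(\ft(k)\big)=H^0\big(\Gamma_0\,\mathcal{G}(k)\big).
\]
The functor $\Gamma_0$ retains exactly the graphs without decorations. Those of degree $0$ have degree $-3$ in $\mathsf{GC}_2$. The right-hand side is therefore a summand of $H^{-3}(\mathsf{GC}_2)$, which is zero.
\end{proof}

\subsection{Proof of Theorems~\textup{1} and~\textup{2}}\label{sec:proofs} --- Let $g\geq8$ and $3\leq k\leq4g-5$. The composite
\[
\ft_g(k)\to\ft(k)\xrightarrow{\ \tau\ }H^{\otimes(k+2)}
\]
is injective by Theorem~\ref{thm:compare} and Proposition~\ref{prop:stable}. It factors through $\tau_g$, which proves Theorem~1.

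Since $\tau$ identifies $\ft(k)$ with $\fm(k)$, Theorem~\ref{thm:compare} also gives
\[
\fm_g(k)=\Gamma_g\big(\fm(k)\big)=\fm(k)\cap H_g^{\otimes(k+2)}.
\]
The first assertion of Theorem~2 follows because $\fm_g(k)\subset\fm_G(k)\subset\fm(k)$.

Let $c_{k,\lambda}$ be the multiplicity of $L_\lambda$ as a composition factor of $\fm(k)$. As $\fm(k)$ is acyclic, we have
\[
[\fm_g(k)]=\sum_\lambda c_{k,\lambda}\sum_i(-1)^i\,[\Gamma_g^i(L_\lambda)]
\]
in the representation ring of $\Sp(H_g)$. By Theorem~\ref{thm:SSW}, this formula for large $g$ shows that the $c_{k,\lambda}$ are the stable multiplicities. For the given $g$ it is the second assertion. \qed

\medskip
We can restate Theorem~1 in terms of groups. Put $\pi=\pi_1(\Sigma_g)$, and let $J_k\subset I_g$ be the subgroup acting trivially on $\pi/\gamma_{k+1}\pi$.

\subsection{Corollary} --- \textit{For $g\geq8$ and $3\leq k\leq4g-4$, the group $J_k/\gamma_kI_g$ is virtually infinite cyclic.}

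\begin{proof}
Hain \cite{Hai97} proved that $(J_n/J_{n+1})\otimes\bC=\fm_g(n)$ for all $n$. The finitely generated nilpotent group $J_k/\gamma_kI_g$ therefore has Hirsch length
\[
\sum_{n<k}\big(\dim\ft_g(n)-\dim\fm_g(n)\big).
\]
By Theorem~1, only $n=2$ contributes, and its contribution is $1$.
\end{proof}

The bound on the weight enters only in Case~4 of the proof of Theorem~\ref{thm:estimate}. That proof uses the composition factors of $A_k$ and ignores the extensions between them. In weight $k=4g-4$, it leaves $\Gamma_g^{k-2}(A_k)$ as the only unstable term that can contribute to the kernel of $\tau_g$. The first case not covered by Theorem~1 would thus follow from a positive answer to the question below.

\subsection{Question} --- \textit{Does $\Gamma_g^{4g-6}(A_{4g-4})$ vanish for $g\geq8$?}

\end{document}
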